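\documentclass[a4paper,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\lk}{\mathfrak k}
\newcommand{\lt}{\mathfrak t}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{exmpl}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Equivariant isospectrality and the inaudibility of the shortest closed geodesic}
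\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Laplace spectrum of a closed Riemannian manifold determines neither the length of the shortest closed geodesic nor the injectivity radius. The groups $U(4)$ and $SO(5)\times SU(2)\times SO(3)$ carry isospectral bi-invariant metrics for which both quantities differ by the factor $\sqrt2$. This isospectrality is equivariant for a two-dimensional torus, and symmetry reduction gives a simply connected homogeneous counterexample in dimension $14$. The proof compares two equivariant traces as sums over relative periodic orbits.
\end{abstract}

\tableofcontents

\section{Introduction}

A closed Riemannian manifold carries a quantum system, the Laplacian, and a classical system, the geodesic flow. Trace formulae link the eigenvalues of the first to the periods of the second, and it is an old question how much of the set of periods can be recovered from the spectrum. The most basic instance concerns the smallest period: do isospectral manifolds have shortest closed geodesics of the same length? We call this length the \emph{systole}.

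Many results point towards a positive answer. Huber \cite{Hub59} proved that the spectrum of a hyperbolic surface determines the lengths of its closed geodesics. For generic metrics this is due to Colin de Verdi\`ere \cite{CdV73}. Chazarain \cite{Cha74} and Duistermaat and Guillemin \cite{DG75} showed that the wave trace can only be singular at periods of the geodesic flow, and generically it is singular at all of them \cite{DG75}. The lengths are also audible for locally symmetric spaces of non-compact type \cite{DKV79}, for Heisenberg manifolds \cite{Pes94} and for flat manifolds \cite{MR03} (see \cite{Cia16} for space forms). Sutton \cite{Sut16} proved the same for generic bi-invariant metrics on compact Lie groups, and took his results as an indication that it should hold for all bi-invariant metrics. Recently Li, Wu and Zhou \cite{LWZ26} used the wave trace to exclude very short closed geodesics in isospectral classes of three-manifolds.

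In the other direction, it is known that the multiplicities of the lengths can differ between isospectral manifolds \cite{Gor86}. The lengths themselves can only escape the wave trace if the contributions of the corresponding orbits vanish to all orders, for example because orbits with different Maslov indices cancel (see \cite[Problems 1 and 2]{Sut16}). Koval and Vig \cite{KV24} achieved such a cancellation to any finite order for convex planar domains. For the systole there is a further obstacle. Sunada's method \cite{Sun85} preserves it, and so does every construction of isospectral quotients of one simply connected homogeneous space, by positivity of the heat kernel (Remark \ref{rem:cover}). To our knowledge no isospectral closed manifolds with different systoles were known.

Symmetries give access to a finer trace. If a compact group $G$ commutes with the Hamiltonian, the traces on the isotypic components are governed by relative periodic orbits, that is, by orbits which close up to an element of $G$ \cite{GU90,Cas06}. Weich \cite{Wei14} combined the flow and the symmetry into one action of the group $F=\R\times G$ on the unreduced phase space, and organized the trace formula by the isotropy groups of this action. In this way no analysis on the reduced space is needed.

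In this article we borrow this action to describe the equivariant traces of two different manifolds, and we answer the above question in the negative. We let a two-dimensional torus $G$ act on
\[
K_1=U(4)\qquad\text{and}\qquad K_2=SO(5)\times SU(2)\times SO(3),
\]
and write both equivariant heat traces as sums over the points with nontrivial $F$-isotropy. For a generic element of $G$ every term is elementary. On $K_2$ half of the terms cancel in pairs, and the other half reproduces the sum for $K_1$ (Theorem \ref{thm:equiv}). The cancelled half contains the shortest orbits. As a result, $K_1$ and $K_2$ are isospectral with systoles $2\pi$ and $\sqrt2\,\pi$. The quotients $K_1/G$ and $K_2/G$ are simply connected and isospectral with systoles $\sqrt2\,\pi$ and $\sqrt{3/2}\,\pi$. In both pairs the injectivity radii differ as well (Theorem \ref{thm:main}).

Isospectrality requires exact identities, so we work with the classical exact formula for the heat kernel of a compact Lie group \cite{Esk64,Ura75}. Two further ingredients have precedents. The passage from equivariant isospectrality to isospectral quotients is used in \cite{Sut10}. The matching of the surviving terms is a form of the splitting of a Vandermonde determinant into even and odd parts. This splitting is known in random matrix theory \cite{Rai03,For06,EL15}, and a closely related factorization underlies the isospectral homogeneous spaces of An, Yu and Yu \cite{AYY13}.

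\section{Definitions and Notations}

\subsection{Spectrum and closed geodesics}

All manifolds are closed and connected, and $\Delta\geq0$ is the Laplacian on functions. Two manifolds are \emph{isospectral} if their eigenvalues $\lambda_j$ agree with multiplicities. Equivalently, their heat traces $\Tr e^{-t\Delta}$ agree for all $t>0$.

\begin{Def}[Length set and systole]
The \emph{length set} $L(M)$ is the set of lengths of all non-constant smoothly closed geodesics of $M$, iterates included. The \emph{systole} is $\sys(M):=\min L(M)$.
\end{Def}

We denote the injectivity radius by $\inj(M)$. If the sectional curvature of $M$ is at most $\kappa>0$, then Klingenberg's lemma \cite[Chapter 5]{CE75} gives
\begin{equation}\label{eq:Klingenberg}
\min\Big\{\frac{\pi}{\sqrt\kappa},\frac{\sys(M)}2\Big\}\leq\inj(M)\leq\frac{\sys(M)}2 .
\end{equation}
The heat trace of a Riemannian product is the product of the heat traces. Its systole is the smallest systole of a factor, and the same holds for the injectivity radius. The \emph{Poisson relation} \cite{Cha74,DG75} states that
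\begin{equation}\label{eq:Poisson}
\operatorname{sing\,supp}\sum_j e^{-is\sqrt{\lambda_j}}\subset\{0\}\cup\pm L(M).
\end{equation}

\subsection{Compact Lie groups and symmetry reduction}

Let $K$ be a compact connected Lie group with a bi-invariant metric, given by an $\Ad$-invariant scalar product on its Lie algebra $\lk$. Let $T$ be a maximal torus with Lie algebra $\lt$, and identify $\lt^*$ with $\lt$ by the scalar product. We set
\[
\Lambda:=\{X\in\lt:\ \exp X=1\},\qquad \Lambda^*:=\{\xi\in\lt:\ \langle\xi,\Lambda\rangle\subset2\pi\Z\}.
\]
Roots are real linear forms, so that $\ad X$ acts on the root space of $\alpha$ by $i\alpha(X)$ for $X\in\lt$. We write $m$ for the number of positive roots, $\rho$ for their half sum, $r$ for $\dim T$ and $W$ for the Weyl group. For $X\in\lt$ we define
\[
p(X):=\prod_{\alpha>0}\alpha(X),\qquad \delta(X):=\prod_{\alpha>0}\sin\frac{\alpha(X)}2 .
\]
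Since $\alpha(\Lambda)\subset2\pi\Z$ for every root, we have
\begin{equation}\label{eq:deltaShift}
\delta(X+Z)=e^{i\langle\rho,Z\rangle}\delta(X),\qquad e^{i\langle\rho,Z\rangle}=\pm1,\qquad Z\in\Lambda .
\end{equation}
The irreducible representations of $K$ are indexed by the dominant elements $\lambda\in\Lambda^*$. Their dimensions and characters are given by Weyl's formulae \cite[Chapter VI]{BtD85}
\begin{equation}\label{eq:Weyl}
d_\lambda=\frac{p(\lambda+\rho)}{p(\rho)},\qquad
(2i)^m\delta(X)\,\chi_\lambda(\exp X)=\sum_{w\in W}\det(w)\,e^{i\langle w(\lambda+\rho),X\rangle}.
\end{equation}
The Laplacian acts on the matrix coefficients of $\lambda$ by the Casimir eigenvalue $|\lambda+\rho|^2-|\rho|^2$.

Now let $G$ be a torus and $\iota:G\to T$ an injective homomorphism. We regard the Lie algebra $\g$ of $G$ as a subspace of $\lt$. The group $G$ acts freely and isometrically on $K$ by $x\mapsto x\,\iota(g)^{-1}$, and on $L^2(K)$ by $(R(g)\Psi)(x)=\Psi(x\,\iota(g))$.

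\begin{Def}[Equivariant heat trace]
For $t>0$ and $g\in G$ we set
\begin{equation}\label{eq:Theta}
\Theta(t,g):=\Tr\big(R(g)e^{-t\Delta}\big)=\sum_\lambda d_\lambda\,\chi_\lambda(\iota(g))\,e^{-t(|\lambda+\rho|^2-|\rho|^2)} .
\end{equation}
\end{Def}

The second expression comes from the Peter-Weyl theorem. The series converges uniformly in $g$, so $\Theta(t,\cdot)$ is continuous.

On the classical side we identify $T^*K\cong TK$ with $K\times\lk$ by left translations. The geodesic flow and the lifted $G$-action are
\[
\Phi_s(x,V)=(x\exp(sV),V),\qquad g(x,V)=\big(x\,\iota(g)^{-1},\Ad(\iota(g))V\big),
\]
and the zero level of the momentum map is $\Omega_0=\{(x,V):V\perp\g\}$. Following \cite{Wei14} we let $F:=\R\times G$ act by $(s,g)z:=g\Phi_s(z)$. The isotropy group of $z=(x,V)$ is
\[
F_z=\{(s,g):\ \exp(sV)=\iota(g)\}.
\]
For $|V|=1$ and $s>0$ the pair $(s,V)$ is encoded by the vector $X=sV$.

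\begin{Def}[Relative period vector]
A \emph{relative period vector} for $g\in G$ is a vector $X\in\lk\setminus\{0\}$ with $\exp X=\iota(g)$. Its norm $|X|$ is the \emph{relative period}.
\end{Def}

We give $M:=K/\iota(G)$ the metric for which $K\to M$ is a Riemannian submersion. Metrics of this kind are called \emph{normal homogeneous}. All the data we need on $K$ and on $M$ can be read off upstairs.

\begin{lem}\label{lem:reduction}
Let $dg$ be the normalized Haar measure on $G$, and let $\alpha_{\max}$ be the largest norm of a root.
\begin{enumerate}
\item[(i)] The heat trace of $K$ is $\Theta(t,1)$, and the heat trace of $M$ is $\int_G\Theta(t,g)\,dg$.
\item[(ii)] $L(K)=\{|X|:X\in\Lambda\setminus\{0\}\}$ and $L(M)=\{|X|:\ X\neq0,\ X\perp\g,\ \exp X\in\iota(G)\}$.
\item[(iii)] The sectional curvature of $K$ is at most $\alpha_{\max}^2/4$, and that of $M$ is at most $\alpha_{\max}^2$.
\end{enumerate}
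\end{lem}

\begin{proof}
The fibers of $K\to M$ are cosets of a subgroup and hence totally geodesic. Pull-back therefore identifies the Laplacian of $M$ with the Laplacian of $K$ on $G$-invariant functions. The projector onto these functions is $\int_GR(g)\,dg$, which gives (i).

By homogeneity it suffices to consider geodesics through the base point. In $K$ these are the curves $\exp(sX)$, and every $X\in\lk$ is conjugate to an element of $\lt$. In $M$ they are the curves $\exp(sX)\iota(G)$ with $X\perp\g$, and such a curve is $1$-periodic if and only if $\exp X\in\iota(G)$. This gives (ii).

For orthonormal $X,Y\in\lk$ the sectional curvature of $K$ is $\frac14|[X,Y]|^2$. If $X,Y\perp\g$, the sectional curvature of $M$ is $\frac14|[X,Y]|^2+\frac34|[X,Y]_\g|^2$, where the subscript denotes the orthogonal projection \cite[Chapter 3]{CE75}. Conjugating $X$ into $\lt$ shows $\|\ad X\|\leq\alpha_{\max}$, and (iii) follows.
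\end{proof}

\section{Equivariant isospectrality}\label{sec:equiv}

In this section we introduce the two groups and show that their equivariant heat traces coincide. The bi-invariant metrics are
\begin{align*}
K_1&=U(4),& |X|^2&=-\tr X^2,\\
K_2&=SO(5)\times SU(2)\times SO(3),& |(X,X',X'')|^2&=-\tfrac12\tr X^2-\tfrac14\tr X'^2-\tfrac14\tr X''^2 .
\end{align*}
Both groups have dimension $16$ and rank $4$. With $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ we parametrize the Lie algebras of maximal tori by
\begin{align*}
X_1(x_1,x_2,x_3,x_4)&:=i\diag(x_1,x_2,x_3,x_4),\\
X_2(y_1,y_2,a,b)&:=\big(\diag(y_1J,y_2J,0),\ aJ,\ \diag(bJ,0)\big).
\end{align*}
In these coordinates $\Lambda=2\pi\Z^4$ for both groups. The remaining data are as follows, where $\rho$ is written as a vector in $\lt$.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
 & K_1 & K_2\\ \hline
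|X|^2 & x_1^2+x_2^2+x_3^2+x_4^2 & y_1^2+y_2^2+\frac12(a^2+b^2)\\
\text{positive roots} & x_j-x_k\quad(j<k) & y_1-y_2,\ y_1+y_2,\ y_1,\ y_2,\ 2a,\ b\\
\rho & (\frac32,\frac12,-\frac12,-\frac32) & (\frac32,\frac12,2,1)\\
|\rho|^2 & 5 & 5\\
p(\rho) & 12 & 6\\
\Vol(T) & (2\pi)^4 & \frac12(2\pi)^4\\
\alpha_{\max}^2 & 2 & 8
\end{array}
\end{equation}
The torus $G:=(\R/2\pi\Z)^2$ is embedded into the two groups by
\[
\iota_1(\theta,\phi):=\exp X_1(\theta,\phi,-\theta,0),\qquad
\iota_2(\theta,\phi):=\exp X_2(\theta,\phi,\theta,\theta).
\]
Objects belonging to $K_\nu$ carry the index $\nu\in\{1,2\}$. In particular $M_\nu:=K_\nu/\iota_\nu(G)$ is a normal homogeneous space of dimension $14$.

\begin{thm}\label{thm:equiv}
For all $t>0$ and $g\in G$ we have $\Theta_1(t,g)=\Theta_2(t,g)$. In particular $K_1$ is isospectral to $K_2$, and $M_1$ is isospectral to $M_2$.
\end{thm}

\begin{rem}
The theorem says that corresponding eigenspaces of $K_1$ and $K_2$ have the same $G$-character. Hence the two quantum representations $(s,g)\mapsto R(g)e^{-is\sqrt\Delta}$ of $F$ are unitarily equivalent. We will see in Section \ref{sec:systole} that the two classical $F$-actions nevertheless have different isotropy groups.
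\end{rem}

The proof has three steps. We first write $\Theta$ as a sum over relative period vectors, then remove the terms which cancel on $K_2$, and finally match the remaining terms. The first step is the classical formula of \cite{Esk64,Ura75}, valid for any $K$. We include its proof because the signs matter.

\begin{lem}\label{lem:trace}
Let $\iota(g)=\exp X_0$ with $X_0\in\lt$ and $\delta(X_0)\neq0$. Then the solutions $X\in\lk$ of $\exp X=\iota(g)$ are the elements of $X_0+\Lambda$, and
\[
\Theta(t,g)=C(t)\sum_{X\in X_0+\Lambda}\frac{p(X)}{\delta(X)}\,e^{-|X|^2/4t},\qquad
C(t):=\frac{\Vol(T)\,e^{t|\rho|^2}}{p(\rho)\,(4\pi t)^{r/2}(4t)^m}.
\]
\end{lem}

\begin{proof}
Every solution $X$ is fixed by $\Ad(\iota(g))$. The fixed space of this map is $\lt$ because $\delta(X_0)\neq0$. This proves the first claim.

The set $\rho+\Lambda^*$ is $W$-invariant. Its elements $\xi$ with $p(\xi)\neq0$ are exactly the vectors $w(\lambda+\rho)$ with $w\in W$ and $\lambda\in\Lambda^*$ dominant, and each of them occurs once. As $p(w\xi)=\det(w)p(\xi)$, equations (\ref{eq:Weyl}) and (\ref{eq:Theta}) give
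\begin{equation}\label{eq:unfold}
(2i)^m\delta(X_0)\,p(\rho)\,e^{-t|\rho|^2}\,\Theta(t,g)=\sum_{\xi\in\rho+\Lambda^*}p(\xi)\,e^{i\langle\xi,X_0\rangle-t|\xi|^2}.
\end{equation}
By Poisson summation we have for all $X\in\lt$
\begin{equation}\label{eq:PSF}
\sum_{\xi\in\rho+\Lambda^*}e^{i\langle\xi,X\rangle-t|\xi|^2}=\frac{\Vol(T)}{(4\pi t)^{r/2}}\sum_{Z\in\Lambda}e^{-i\langle\rho,Z\rangle}e^{-|X+Z|^2/4t}.
\end{equation}
Now $p(-i\nabla)e^{-|X|^2/4t}=q(X)e^{-|X|^2/4t}$, where $q$ is a polynomial of degree $m$ with top order part $(i/2t)^mp$. The polynomial $q$ changes sign under every root reflection, so it is divisible by $p$. Hence $q=(i/2t)^mp$. We apply $p(-i\nabla)$ to (\ref{eq:PSF}), set $X=X_0$ and insert the result into (\ref{eq:unfold}). With (\ref{eq:deltaShift}) this yields the formula.
\end{proof}

Both groups have $r=4$ and $m=6$, so (\ref{eq:table}) shows that $C_1(t)=C_2(t)=:C(t)$. We fix $(\theta,\phi)\in\R^2$ such that
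\[
D:=\sin\theta\,\sin^2\frac\theta2\,\sin\frac\phi2\,\sin\frac{\theta-\phi}2\,\sin\frac{\theta+\phi}2\neq0,
\]
and let $g\in G$ be its class. From the lists of positive roots we obtain
\begin{equation}\label{eq:deltas}
\delta_1\big(X_1(\theta,\phi,-\theta,0)\big)=-D,\qquad \delta_2\big(X_2(\theta,\phi,\theta,\theta)\big)=D .
\end{equation}
Thus Lemma \ref{lem:trace} applies to both groups. Let $\mathcal Y$ be the set of all points
\[
y=(\theta,\phi,\theta,0)+2\pi(n_1,n_2,n_3,n_4),\qquad n\in\Z^4 .
\]
For such a point put $\epsilon(y):=(-1)^{n_1+n_2+n_3+n_4}$. For a polynomial $P$ on $\R^4$ we define the absolutely convergent sum
\[
S(P):=\sum_{y\in\mathcal Y}\epsilon(y)\,P(y)\,e^{-(y_1^2+y_2^2+y_3^2+y_4^2)/4t}.
\]

\begin{lem}\label{lem:cancel}
For $\nu=1,2$ we have $\Theta_\nu(t,g)=C(t)\,S(P_\nu)/D$, where
\begin{align*}
P_1(y)&:=(y_1-y_2)(y_1+y_3)(y_1-y_4)(y_2+y_3)(y_2-y_4)(y_3+y_4),\\
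P_2(y)&:=2y_1y_2(y_1^2-y_2^2)(y_3^2-y_4^2).
\end{align*}
\end{lem}

\begin{proof}
The relative period vectors for $g$ in $K_1$ are $X=X_1(y_1,y_2,-y_3,y_4)$ with $y\in\mathcal Y$. For these we have $p_1(X)=-P_1(y)$. By (\ref{eq:deltaShift}) and (\ref{eq:deltas}) we also have $\delta_1(X)=-\epsilon(y)D$. This proves the case $\nu=1$.

The relative period vectors for $g$ in $K_2$ are $X=X_2(y_1,y_2,a,b)$ with
\[
y_1=\theta+2\pi n_1,\quad y_2=\phi+2\pi n_2,\quad a=\theta+2\pi j,\quad b=\theta+2\pi k,\qquad (n_1,n_2,j,k)\in\Z^4 .
\]
Since $\langle\rho_2,X\rangle=\frac32y_1+\frac12y_2+a+\frac12b$, we get $\delta_2(X)=(-1)^{n_1+n_2+k}D$. The sign depends on the winding number $k$ in $SO(3)$, but not on the winding number $j$ in $SU(2)$. Lemma \ref{lem:trace} now reads
\begin{equation}\label{eq:K2sum}
\Theta_2(t,g)=\frac{C(t)}D\sum_{n_1,n_2,j,k}(-1)^{n_1+n_2+k}\,2y_1y_2(y_1^2-y_2^2)\,ab\;e^{-\left(y_1^2+y_2^2+\frac12(a^2+b^2)\right)/4t}.
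\end{equation}
Exchanging $j$ and $k$ exchanges $a$ and $b$, and it multiplies the summand by $(-1)^{j+k}$. Therefore the terms with $j+k$ odd cancel in pairs.

The pairs $(j,k)$ with even sum are parametrized bijectively by $j=n_3+n_4$ and $k=n_3-n_4$ with $(n_3,n_4)\in\Z^2$. With $y_3=\theta+2\pi n_3$ and $y_4=2\pi n_4$ we have $a=y_3+y_4$ and $b=y_3-y_4$. Consequently
\[
(-1)^k=(-1)^{n_3+n_4},\qquad ab=y_3^2-y_4^2,\qquad \tfrac12(a^2+b^2)=y_3^2+y_4^2,
\]
and the remaining sum in (\ref{eq:K2sum}) is $S(P_2)$.
\end{proof}

\begin{lem}\label{lem:match}
$S(P_1)=S(P_2)$.
\end{lem}

\begin{proof}
The exchange $y_1\leftrightarrow y_3$ and the reflection $y_4\mapsto-y_4$ preserve the set $\mathcal Y$, the sign $\epsilon$ and the Euclidean norm. Hence $S(P)=S(\overline P)$, where $\overline P$ is the average of $P$ over the group of order four which they generate. We show that $\overline P_1=\overline P_2$.

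Put $u=y_1+y_3$, $v=y_1-y_3$ and $w=y_1y_3$. The exchange fixes $u$ and $w$ and reverses the sign of $v$. From $(y_1-z)(y_3+z)=w-z^2+vz$ we get
\[
P_1=u\,(w-y_2^2+vy_2)(w-y_4^2+vy_4)(y_2-y_4).
\]
The part which is even in $v$ is $u\big[(w-y_2^2)(w-y_4^2)+v^2y_2y_4\big](y_2-y_4)$. Taking the part of this which is even in $y_4$, we find
\[
\overline P_1=uy_2\big[(w-y_2^2)(w-y_4^2)-v^2y_4^2\big].
\]
The polynomial $P_2$ is already even in $y_4$. Using $y_1^3+y_3^3=u(v^2+w)$ we obtain
\begin{align*}
\overline P_2&=y_2\big[y_1(y_1^2-y_2^2)(y_3^2-y_4^2)+y_3(y_3^2-y_2^2)(y_1^2-y_4^2)\big]\\
&=uy_2\big[w^2-(v^2+w)y_4^2-wy_2^2+y_2^2y_4^2\big]=\overline P_1 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Lemmas \ref{lem:cancel} and \ref{lem:match} give $\Theta_1(t,g)=\Theta_2(t,g)$ on the dense subset of $G$ where $D\neq0$. By continuity the equality holds on all of $G$. The two isospectrality statements follow from Lemma \ref{lem:reduction}(i).
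\end{proof}

\begin{exmpl}\label{ex:check}
The isospectrality of $K_1$ and $K_2$ can be confirmed independently on the spectral side. Let $\mu_k:=\sum_{x\in\Z+1/2}x^ke^{-tx^2}$, so that $\mu_k=0$ for odd $k$. By the dimension formula and the Cauchy-Binet formula, the heat trace of $U(4)$ is a constant multiple of
\[
e^{5t}\det(\mu_{j+k})_{0\leq j,k\leq3}=e^{5t/2}(\mu_2\mu_6-\mu_4^2)\cdot e^{5t/2}(\mu_0\mu_4-\mu_2^2).
\]
For the same reason the first factor is a multiple of the heat trace of $SO(5)$. The second factor equals $\frac12\sum(x^2-x'^2)^2e^{-t(x^2+x'^2-5/2)}$, summed over $x,x'\in\Z+\frac12$. One of the integers $x\pm x'$ is even and the other is odd. Calling them $2n$ and $2l+1$, we get a multiple of
\[
\sum_{n\geq1}n^2e^{-2t(n^2-1)}\cdot\sum_{l\geq0}(2l+1)^2e^{-2tl(l+1)},
\]
which is the heat trace of $SU(2)\times SO(3)$. The overall constant is $1$, as one sees from $t\to\infty$. The first positive eigenvalues have the following multiplicities $\sum d_\lambda^2$.
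\[
\begin{array}{c|c|c|c}
\text{eigenvalue}&K_1&K_2&\text{total}\\ \hline
4&2(4^2+1^2)&5^2+3^2&34\\
6&2(6^2+4^2)&10^2+2^2&104\\
8&15^2&15^2&225\\
10&2(20^2+10^2+10^2+4^2)&30^2+14^2+10^2+6^2&1232
\end{array}
\]
\end{exmpl}

\section{Inaudibility of the systole}\label{sec:systole}

We now turn to the classical side. Section \ref{sec:periods} determines the shortest periods before and after reduction. In Section \ref{sec:proof} we combine them with Theorem \ref{thm:equiv}.

\subsection{The shortest relative periodic orbits}\label{sec:periods}

For the groups themselves the whole length set is easy to find.

\begin{prop}\label{prop:groups}
We have
\[
L(K_1)=\{2\pi\sqrt N:\ N=1,2,\dots\},\qquad L(K_2)=\{\sqrt2\,\pi\sqrt N:\ N=1,2,\dots\}.
\]
In both groups the systole is attained by a non-contractible closed geodesic.
\end{prop}

\begin{proof}
By Lemma \ref{lem:reduction}(ii) and (\ref{eq:table}), the squared lengths are the nonzero values at integer points of
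\[
4\pi^2(n_1^2+n_2^2+n_3^2+n_4^2)\qquad\text{and}\qquad 2\pi^2\big((n_1+n_2)^2+(n_1-n_2)^2+j^2+k^2\big),
\]
respectively. Every positive integer is a sum of four squares, and among any four integers two have the same parity. This gives both length sets. The vectors $X_1(2\pi,0,0,0)$ and $X_2(0,0,0,2\pi)$ have minimal norm, and the corresponding loops generate $\pi_1(U(4))$ and $\pi_1(SO(3))$.
\end{proof}

For the quotients we have to consider all relative periodic orbits in $\Omega_0$. This includes those belonging to elements $g$ with $D=0$, whose relative period vectors need not lie in $\lt$.

\begin{prop}\label{prop:quotients}
$\sys(M_1)=\sqrt2\,\pi$ and $\sys(M_2)=\sqrt{3/2}\,\pi$.
\end{prop}

\begin{proof}
Write $\iota_\nu(\theta,\phi)=\exp(\theta A+\phi B)$, so that
\begin{align*}
A&=X_1(1,0,-1,0),& B&=X_1(0,1,0,0)&&\text{for }\nu=1,\\
A&=X_2(1,0,1,1),& B&=X_2(0,1,0,0)&&\text{for }\nu=2 .
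\end{align*}
By Lemma \ref{lem:reduction}(ii) we have to minimize $|X|$ over all $X\in\lk_\nu\setminus\{0\}$ with $X\perp A$, $X\perp B$ and $\exp X=\iota_\nu(\theta,\phi)$ for some $(\theta,\phi)$. The vectors
\begin{equation}\label{eq:minimizers}
X_1(\pi,0,\pi,0)\qquad\text{and}\qquad X_2\big(\tfrac\pi2,0,-\tfrac{3\pi}2,\tfrac\pi2\big)
\end{equation}
satisfy these conditions with $(\theta,\phi)=(\pi,0)$ and $(\frac\pi2,0)$. Their squared norms are $2\pi^2$ and $\frac32\pi^2$. It remains to prove the lower bounds.

Let $X$ be any vector satisfying the conditions. Replacing $X$ by $-X$ if necessary, we can assume $\theta\in[0,\pi]$. The group $K_1$ acts on $\C^4$, and the three factors of $K_2$ act on $\C^5$, $\C^2$ and $\C^3$. We call these spaces the \emph{blocks}. In every block $A$ has the simple eigenvalues $\pm i$, its other eigenvalues are zero, and $BA=0$. So $\exp X$ acts by $e^{\pm i\theta}$ on the $\pm i$-eigenspace of $A$.

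In each block let $E$ be the sum of the eigenspaces of $\exp X$ for the eigenvalues $e^{i\theta}$ and $e^{-i\theta}$. This space is $X$-invariant and contains the image of $A$, so $\dim E\geq2$. An eigenvalue $is$ of $X$ on $E$ satisfies $s\in\pm\theta+2\pi\Z$. Hence
\[
|s|=\theta\qquad\text{or}\qquad |s|\geq2\pi-\theta\geq\theta .
\]

\emph{Step 1: In some block there is such an eigenvalue with $|s|\geq2\pi-\theta$.} Suppose not. Then $\theta<\pi$, and in every block $X$ acts as $\pm i\theta$ on the $e^{\pm i\theta}$-eigenspace of $\exp X$. This implies $XA=\theta A^2$ in every block, and therefore $0=\langle X,A\rangle=\theta|A|^2$. So $\theta=0$. Now $X$ vanishes on the fixed space of $\exp X=\exp(\phi B)$, and in particular on $\ker B$. The elements of $\lk_\nu$ which vanish on $\ker B$ in every block form the line $\R B$. As $X\perp B$ we conclude $X=0$, a contradiction.

\emph{Step 2: The case $\nu=1$.} Since $\dim E\geq2$, Step 1 gives
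\[
|X|^2\geq(2\pi-\theta)^2+\theta^2=2\pi^2+2(\pi-\theta)^2\geq2\pi^2 .
\]

\emph{Step 3: The case $\nu=2$.} The spectrum of a matrix in $\mathfrak{so}(5)$, $\mathfrak{su}(2)$ or $\mathfrak{so}(3)$ is symmetric about zero. In the block found in Step 1 we thus have $-\tr X^2\geq2(2\pi-\theta)^2$. In the two other blocks we have $-\tr X^2\geq2\theta^2$. The weights $\frac12,\frac14,\frac14$ of the blocks in the metric add up to $1$, and the smallest is $\frac14$. As $2\pi-\theta\geq\theta$, it follows that
\[
|X|^2\geq\tfrac12(2\pi-\theta)^2+\tfrac32\theta^2=\tfrac32\pi^2+2\big(\theta-\tfrac\pi2\big)^2\geq\tfrac32\pi^2 .\qedhere
\]
\end{proof}

\begin{rem}
In the notation of (\ref{eq:K2sum}), the shortest closed geodesics of $K_2$ have $(j,k)=(\pm1,0)$ or $(0,\pm1)$, and the second vector in (\ref{eq:minimizers}) has $(j,k)=(-1,0)$. In both cases $j+k$ is odd. The systoles of $K_2$ and $M_2$ are thus attained in the families of orbits which cancel.
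\end{rem}

\subsection{Proof of the inaudibility}\label{sec:proof}

The last ingredient is topological.

\begin{lem}\label{lem:pi1}
$M_1$ and $M_2$ are simply connected.
\end{lem}

\begin{proof}
Since $G$ is connected, $\pi_1(M_\nu)$ is the cokernel of $\pi_1(G)\to\pi_1(K_\nu)$. The loop $\phi\mapsto\iota_1(0,\phi)$ has determinant $e^{i\phi}$, so it generates $\pi_1(U(4))$. In $\pi_1(K_2)=\pi_1(SO(5))\times\pi_1(SO(3))=(\Z/2\Z)^2$, the loops $\iota_2(0,\cdot)$ and $\iota_2(\cdot,0)$ represent $(1,0)$ and $(1,1)$. Both maps are therefore onto.
\end{proof}

This brings us to the main result.

\begin{thm}\label{thm:main}
Neither the length of the shortest closed geodesic nor the injectivity radius of a closed Riemannian manifold is determined by the Laplace spectrum. More precisely:
\begin{enumerate}
\item[(i)] The groups $K_1=U(4)$ and $K_2=SO(5)\times SU(2)\times SO(3)$, with the bi-invariant metrics of Section \ref{sec:equiv}, are isospectral. They satisfy $L(K_1)=\sqrt2\cdot L(K_2)$ and
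\[
\sys(K_1)=2\pi,\qquad \sys(K_2)=\sqrt2\,\pi,\qquad \inj(K_1)=\pi,\qquad \inj(K_2)=\frac\pi{\sqrt2}.
\]
The shortest non-contractible loops also have the lengths $2\pi$ and $\sqrt2\,\pi$.
\item[(ii)] The $14$-dimensional normal homogeneous spaces $M_1$ and $M_2$ are simply connected and isospectral. They satisfy
\[
\sys(M_1)=\sqrt2\,\pi,\qquad \sys(M_2)=\sqrt{\tfrac32}\,\pi,\qquad \inj(M_2)\leq\sqrt{\tfrac38}\,\pi<\frac\pi{\sqrt2}=\inj(M_1).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Both pairs are isospectral by Theorem \ref{thm:equiv}. The statements on lengths follow from Propositions \ref{prop:groups} and \ref{prop:quotients}, because a shortest non-contractible loop is a closed geodesic. Simple connectivity is Lemma \ref{lem:pi1}.

By Lemma \ref{lem:reduction}(iii) and (\ref{eq:table}), the sectional curvatures of $K_1$, $K_2$ and $M_1$ are bounded by $\kappa=\frac12$, $2$ and $2$, respectively. In all three cases $\pi/\sqrt\kappa\geq\sys/2$, so (\ref{eq:Klingenberg}) gives $\inj=\sys/2$. The bound for $M_2$ is the right inequality in (\ref{eq:Klingenberg}).
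\end{proof}

The systole remains inaudible when the underlying manifold is fixed.

\begin{cor}
\begin{enumerate}
\item[(i)] In every dimension $n\geq14$ there are isospectral homogeneous manifolds with different systoles and different injectivity radii. For $n\neq15$ they can be chosen simply connected.
\item[(ii)] For every $N$ there is a closed simply connected manifold with $N$ isospectral homogeneous metrics whose systoles are pairwise different.
\item[(iii)] For every $N$ there is a compact connected Lie group with $N$ isospectral bi-invariant metrics whose systoles, and whose injectivity radii, are pairwise different.
\end{enumerate}
\end{cor}

\begin{proof}
For (i) and $n>14$ take the products of $M_1$ and $M_2$ with the unit sphere $S^{n-14}$. For (ii) choose $1\leq c_1<\dots<c_N<2/\sqrt3$, and let $cM$ denote $M$ with all lengths multiplied by $c$. The products
\[
c_jM_2\times\prod_{k\neq j}c_kM_1,\qquad j=1,\dots,N,
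\]
are diffeomorphic and isospectral. Since $c_j\sqrt{3/2}<\sqrt2$, the $j$-th product has systole $c_j\sqrt{3/2}\,\pi$. For (iii) replace $M_\nu$ by $K_\nu$. The $j$-th product then has systole $c_j\sqrt2\,\pi$ and injectivity radius $c_j\pi/\sqrt2$.
\end{proof}

\begin{rem}
Applying (\ref{eq:Poisson}) to $K_1$ shows that the wave trace of $K_2$ is smooth at $\sqrt2\,\pi\sqrt N$ for every odd $N$, and in particular at the systole. So the result of \cite{Sut16} for generic bi-invariant metrics does not extend to all bi-invariant metrics. The abstract of \cite{Sut16} also mentions products of tori, simple groups and simply connected groups among the groups for which every bi-invariant metric has audible lengths. In view of $K_2$, this cannot be read as covering arbitrary products of simple groups. We claim no novelty for the cancellation at leading order on $SU(2)\times SO(3)$, which we believe was already noticed by Sutton.
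\end{rem}

\begin{rem}\label{rem:cover}
Locally homogeneous manifolds as in Theorem \ref{thm:main} cannot be locally isometric, for the following standard reason. Let $M=\Gamma\backslash\tilde M$, where $\tilde M$ is simply connected and homogeneous with heat kernel $h_t$ and base point $o$. Then $\Tr e^{-t\Delta}-\Vol(M)h_t(o,o)$ is the integral of $\sum_{\gamma\neq1}h_t(x,\gamma x)$ over a fundamental domain, and all terms of this sum are positive. By Varadhan's formula and Gaussian upper bounds, $-4t$ times the logarithm of the integral tends, as $t\to0$, to the squared length of the shortest non-contractible loop. The contractible closed geodesics are those of $\tilde M$. Hence $\tilde M$ and the spectrum together determine $\sys(M)$.
\end{rem}

\begin{rem}
We do not know whether the systole is audible in dimensions below $14$, nor whether the ratio of the systoles of two isospectral manifolds can exceed $\sqrt2$.
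\end{rem}

\end{document}
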